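# Bifurcation theorem for the quasinormal spectrum of a Kerr black hole with nearly extremal spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit of the quasinormal spectrum of the Teukolsky equation, for any integer spin weight, as a Kerr black hole of unit mass becomes extremal. All angular and azimuthal numbers are taken together, and the frequency ranges over compact sets off the imaginary axis. By complex scaling we show that the extremal black hole has a discrete spectrum in the plane cut along the rays $m/2-i[0,\infty)$, $m\in\mathbb Z$. Away from the rays the subextremal frequencies converge to this spectrum with multiplicities. The remaining, zero-damped, frequencies condense on the rays. Near $m/2$ they correspond one-to-one to the roots of Detweiler's equation, uniformly in the overtone number. Their number along the initial segment of length $Y$ of a ray is $Y^2/(2\kappa^2)+O(1/\kappa)$, where $\kappa$ is the surface gravity.

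## 1. Introduction

Consider a Kerr black hole of mass $1$ and angular momentum $a\in[0,1]$. Its horizons are at $r=1\pm\varepsilon$, where $\varepsilon=\sqrt{1-a^2}$, and its surface gravity is $\kappa=\varepsilon/(2+2\varepsilon)$. The black hole is extremal if $a=1$. Scalar, electromagnetic and gravitational perturbations obey the Teukolsky equation [21] with spin weight $s=0,\pm1,\pm2$. A complex number $\omega$ is a quasinormal frequency if there is a solution proportional to $e^{-i\omega t+im\varphi}$ that is ingoing at the horizon and outgoing at infinity; see Section 2.

In the tortoise coordinate the horizon is an asymptotically cylindrical end. For $a<1$ the coefficients of the equation reach their limits exponentially, at the rate $2\kappa$. For $a=1$ they converge only like the inverse of the coordinate. The limit $a\to1$ is therefore singular.

Starting with Detweiler [6], formal asymptotics and numerical work [3, 5, 11, 18, 23, 24] have produced a conjectural picture, known as the bifurcation of the spectrum. Some modes stay damped and tend to modes of the extremal black hole. The others are zero-damped: their frequencies approach the real points $m/2$ at the rate $\kappa$, and their overtones merge into new branch cuts. Whether damped modes also accumulate at $m/2$ has been disputed; see [25]. Our aim is to prove this picture and to decide the disputed point.

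To our knowledge the picture has not been proved for rotating black holes. Joykutty [12] established zero-damped modes for the conformal Klein–Gordon equation on Reissner–Nordström–de Sitter spacetimes. Hintz [10] located all Klein–Gordon frequencies of size $O(\kappa)$ on the same spherically symmetric spacetimes. An exact WKB study of the Reissner–Nordström case appears in [15]. Quasinormal modes have been rigorously defined for extremal Reissner–Nordström by Gajic and Warnick [7], and for subextremal Kerr in [8, 19]. For extremal Kerr, Teixeira da Costa [20] excluded modes in the closed upper half-plane away from $0$ and $m/2$.

Our starting point is the idea of Kalvin [13]. If the coefficients on a cylindrical end are analytic in the axial variable, then complex scaling produces an analytic family of sectorial forms, and no rate of convergence is needed. We use this to pass through a limit in which the rate is lost. Complex scaling at spatial infinity of a black hole was used earlier in [1, 19].

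The proof has three steps: (i) construction of sectorial forms that are uniform up to $a=1$; (ii) localization of the frequencies with large angular momentum; (iii) analysis near the thresholds $m/2$.

In step (i) we first apply Whiting's integral transform [22], whose extremal version is due to [20]. That such transformations preserve the quasinormal spectrum was observed in [4, 9]. After the transform, a single ray makes both leading terms of the potential sectorial, for all frequencies off the cuts. Near the cuts we use two other rays, related to the first by a Stokes relation. Step (ii) applies the same forms along a full contour. Step (iii) justifies the matching of [6], uniformly in the overtone number.

Section 2 defines the frequencies, and Section 3 states and discusses the theorem. Sections 4 and 5 carry out step (i), Section 6 step (ii), and Section 7 step (iii). The proof is completed in Section 8.

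## 2. Quasinormal frequencies of subextremal and extremal black holes

Fix $s\in\mathbb Z$. For $m\in\mathbb Z$, separation of variables leads to the angular operator
$$
-\frac1{\sin\theta}\partial_\theta\sin\theta\,\partial_\theta+\frac{(m+s\cos\theta)^2}{\sin^2\theta}+s^2-c^2\cos^2\theta+2cs\cos\theta,\qquad c=a\omega, \tag{2.1}
$$
in $L^2((0,\pi),\sin\theta\,d\theta)$, with the Friedrichs domain. For $c=0$ it has the simple eigenvalues $\ell(\ell+1)$, $\ell\ge\max(|m|,|s|)$.

The terms containing $c$ are bounded. By perturbation theory [14, Ch. VII], for $c$ in a fixed disk the eigenvalues, repeated according to algebraic multiplicity, can be labelled so that
$$
E_\ell(c)=\ell(\ell+1)+O(1) \tag{2.2}
$$
uniformly in $m$ and $\ell$. There is $\ell_0$, independent of $m$, such that $E_\ell$ is simple and holomorphic for $\ell\ge\ell_0$. Symmetric holomorphic functions of the remaining eigenvalues are holomorphic in $c$. For real $c$ all eigenvalues are real and simple. We then number them increasingly, and each is holomorphic near $c$.

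For an angular eigenvalue $E$ the radial Teukolsky equation is
$$
\Delta^{-s}(\Delta^{s+1}R')'+\Bigl(\frac{K^2-2is(r-1)K}{\Delta}+4is\omega r-E+s(s+1)-a^2\omega^2+2am\omega\Bigr)R=0,
$$
where $\Delta=r^2-2r+a^2$ and $K=(r^2+a^2)\omega-am$. Put $x=r-1$ and
$$
p=2\omega+is,\quad q=2\omega-is,\quad k=2\omega-am,\quad \sigma=-ik,\quad \mu=E-7\omega^2 .
$$
For $\varepsilon>0$ we also use the rescaled frequency $\nu=-\sigma/\varepsilon$, so that
$$
\omega=\tfrac12am-\tfrac i2\varepsilon\nu. \tag{2.3}
$$
Since $\Delta=x^2-\varepsilon^2$ and $K-isx=\omega\Delta+qx+k$, the function $u=\Delta^{s/2}R$ satisfies
$$
(\Delta u')'+\Bigl(\frac{(qx+k)^2}{\Delta}+\omega^2x^2+2\omega px-q^2-\mu\Bigr)u=0,\qquad x>\varepsilon. \tag{2.4}
$$

For every $a$, spatial infinity produces a branch cut on the negative imaginary axis. The problem is also symmetric under $(\omega,m)\mapsto(-\bar\omega,-m)$. We therefore work in the half-plane $\mathbb H=\{\operatorname{Re}\omega>0\}$, and we write
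$$
\mathcal L_m=\{m/2-iy: y\ge0\}.
$$
For $a=1$, the condition $\omega\notin\mathcal L_m$ means that $\sigma\notin(-\infty,0]$. We then take $|\arg\sigma|<\pi$.

We use the classical theory of an irregular singular point of rank one with distinct characteristic roots [17, Ch. 7, §2]. Take a formal solution and a ray on which it is maximally recessive. There is a unique solution with this asymptotic behaviour on the ray. The asymptotics holds, and may be differentiated, in the sector of opening $3\pi$ bisected by the ray. The solution is given by a locally uniformly convergent Volterra series, so it depends holomorphically on parameters.

Define a solution of $\chi'/\chi=-i(qx+k)/\Delta$ by
$$
\chi=\Delta^{-iq/2}\Bigl(\frac{x+\varepsilon}{x-\varepsilon}\Bigr)^{\nu/2}\quad(\varepsilon>0),\qquad \chi=x^{-iq}e^{-\sigma/x}\quad(\varepsilon=0).
$$

**Definition 2.1.** The *outgoing solution* of (2.4) is fixed by $u_\infty\sim x^{ip-1}e^{i\omega x}$ as $x\to\infty$ along $\arg x=\pi/2-\arg\omega$. The *ingoing solution* is $u_H=\chi f$, where:

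- for $\varepsilon>0$, $f$ is the Frobenius solution holomorphic at $x=\varepsilon$ with $f(\varepsilon)=1/\Gamma(1-iq-\nu)$;
- for $\varepsilon=0$, $f\to1$ as $x\to0$ along $\arg x=\arg\sigma$.

Both solutions are continued to $x>\varepsilon$. The *Jost function* is $D(\omega,E)=\Delta(u_Hu_\infty'-u_H'u_\infty)$.

The Gamma factor removes the poles of the Frobenius coefficients. Thus $D$ is holomorphic in $\mathbb H\times\mathbb C$ for $a<1$, and in $(\mathbb H\setminus\mathcal L_m)\times\mathbb C$ for $a=1$. For $a<1$ it vanishes exactly when $u_\infty/\chi$ is holomorphic at the horizon, which is the usual quasinormal condition.

**Definition 2.2.** A point $\omega$ of the above domain is a *quasinormal frequency* with azimuthal number $m$ if $D(\omega,E_\ell(a\omega))=0$ for some $\ell$. Its *multiplicity* is the limit, as $N\to\infty$, of the order of vanishing of $\prod_{\ell\le N}D(\omega,E_\ell(a\omega))$. We denote by $Q(a)$ the set of all quasinormal frequencies in $\mathbb H$, with multiplicities summed over $m\in\mathbb Z$.

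## 3. Bifurcation theorem

We first introduce the model equation for the zero-damped modes. For $m\ge1$ and $\ell\ge\max(m,|s|)$ define $\lambda=\lambda_{\ell m}$ by
$$
\lambda^2=E_\ell(m/2)-\tfrac74m^2+\tfrac14,
$$
with either $\lambda\ge0$, or $\lambda=-i\delta$ and $\delta>0$. In the first case put $Z=0$. In the second case put
$$
Z=(-2im\varepsilon)^{2\lambda}\,\frac{\Gamma(-2\lambda)^2}{\Gamma(2\lambda)^2}\prod_\pm\frac{\Gamma(\frac12+\lambda-im\pm s)}{\Gamma(\frac12-\lambda-im\pm s)}, \tag{3.1}
$$
where $-i=e^{-i\pi/2}$. Detweiler's equation [6, 24] takes the form
$$
M(\nu):=\frac1{\Gamma(\frac12+\lambda-\nu)}-\frac{Z}{\Gamma(\frac12-\lambda-\nu)}=0. \tag{3.2}
$$
For $\lambda\ge0$ its roots are $\nu_{\ell n}=n+\frac12+\lambda$, $n=0,1,\dots$. For $\lambda=-i\delta$ we show in Lemma 7.1 that it has one simple root $\nu_{\ell n}$ in each strip $n<\operatorname{Re}\nu<n+1$, $n\ge0$, and no others.

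**Theorem 3.1.** *Let $s\in\mathbb Z$. All frequencies below are counted with multiplicities.*

1. *Every compact subset of $\mathbb H$ contains finitely many points of $Q(1)$. For each $m\ge1$, some neighbourhood of $m/2$ contains no extremal frequency with azimuthal number $m$.*

2. *Let $U$ be a bounded open set with $\overline U\subset\mathbb H\setminus\bigcup_m\mathcal L_m$ and $\partial U\cap Q(1)=\varnothing$. Then for $a$ close to $1$ the sets $Q(a)$ and $Q(1)$ have the same number of points in $U$. This also holds for each azimuthal number separately.*

3. *For each $m\ge1$ there is $\rho>0$ with the following property. For $a<1$ close to $1$ there is a family of simple zeros $\omega_{\ell n}$ of the functions $D(\omega,E_\ell(a\omega))$, indexed by*
$$
\ell\ge\max(m,|s|),\qquad n\ge0,\qquad \kappa(\ell+n)\le2\rho .
$$
*The frequencies with azimuthal number $m$ in the disk $|\omega-m/2|<\rho$ are exactly the members of this family that lie in the disk. Moreover,*
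$$
\omega_{\ell n}=\frac m2-i\kappa\bigl(\nu_{\ell n}+o(1)\bigr)\qquad\text{as }\kappa(\ell+n)\to0. \tag{3.3}
$$

4. *For $m\ge1$ and $Y>0$, the number of points of $Q(a)$ in the rectangle $|\operatorname{Re}\omega-m/2|\le\frac14$, $|\operatorname{Im}\omega|\le Y$ is*
$$
\frac{Y^2}{2\kappa^2}+O(\kappa^{-1})\qquad\text{as }a\to1 .
$$

5. *In $\mathbb H$, the upper and lower set limits of $Q(a)$ as $a\uparrow1$ both equal $Q(1)\cup\bigcup_{m\ge1}\mathcal L_m$.*

Assertion 2 describes the damped modes, and assertions 3 and 4 the zero-damped ones. By assertion 5 there is no third family at bounded frequencies off the imaginary axis. Assertion 1 excludes accumulation of damped modes at $m/2$. The formal limit $\nu\to\infty$ of (3.2) does have a sequence of solutions tending to $m/2$. By (7.1) below, they satisfy $\arg\sigma>\pi$, so they lie beyond the cut.

For $\lambda\ge0$, formula (3.3) is the familiar expression $m/2-i\kappa(n+\frac12+\lambda)+o(\kappa)$ of [11, 23, 24]. For $\lambda=-i\delta$ that expression is not asymptotically exact. As $a\to1$, the number $Z$ runs infinitely often around a circle. By (3.2) the root $\nu_{\ell n}$ is an injective holomorphic function of $Z$. Hence $(\omega_{\ell n}-m/2)/\kappa$ has no limit, and its limit points fill a Jordan curve. A small correction of this kind was derived formally in [24].

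The case $\lambda=-i\delta$ includes all modes with $\ell=m\ge\max(2,|s|)$, in particular the gravitational mode $\ell=m=2$. Indeed, testing (2.1) on $(1-\cos\theta)^{(m+s)/2}(1+\cos\theta)^{(m-s)/2}$ gives $E_m(m/2)\le m(m+1)$, and so $\lambda^2<0$.

The theorem makes no assertion about the imaginary axis, where the axisymmetric zero-damped modes are expected, or about the regime $|\omega|\to\infty$.

## 4. Whiting's transform and the scaled end

Consider the equation
$$
((X^2-1)G')'-2i(qX+p)G'+(\varepsilon^2\omega^2X^2+2\omega kX-\mu-q^2-iq)G=0. \tag{4.1}
$$
The substitution
$$
X=\cosh\xi,\qquad w=(\sinh\xi)^{1/2}(X-1)^{-2i\omega}(X+1)^{-s}G \tag{4.2}
$$
turns it into
$$
w''=Vw,\qquad V=\mu+\frac14-\varepsilon^2\omega^2X^2-2\omega kX-\frac{8\omega^2}{X-1}-\frac{2s^2}{X+1}-\frac1{4(X^2-1)}. \tag{4.3}
$$
Primes on $w$ denote $\xi$-derivatives. The potential $V$ is holomorphic and $2\pi i$-periodic in $\operatorname{Re}\xi>0$. For $\omega\in\mathbb H$ we have $4i\omega\notin\mathbb Z$, so (4.1) has a unique solution holomorphic at $X=1$ with $G(1)=1$. Let $w_0$ be the corresponding solution of (4.3).

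The complex scaling consists in replacing the real $\xi$-axis at infinity by the ray $\tau>0$, where
$$
\tau=-\tfrac i2\omega e^{\xi},\qquad \arg\tau=\arg\omega-\tfrac\pi2+\operatorname{Im}\xi .
$$
Since $-i\omega X=\tau-\omega^2/(4\tau)$, we have
$$
V=\mu+\tfrac14+\varepsilon^2\tau^2+2\sigma\tau+O\Bigl(\varepsilon^2+\frac{1+|\sigma|}{|\tau|}\Bigr),\qquad\operatorname{Re}\xi\ge\tfrac12, \tag{4.4}
$$
uniformly for $\omega$ in compact subsets of $\mathbb H$. Let $w_\infty$ be the solution that decays on this ray, normalized by
$$
w_\infty\sim\tau^{\nu-1/2}e^{-\varepsilon\tau}\quad(\varepsilon>0),\qquad w_\infty\sim\tau^{-1/4}e^{-2\sqrt{2\sigma\tau}}\quad(\varepsilon=0). \tag{4.5}
$$
For $\varepsilon=0$ the singular point has rank one in the variable $\sqrt\tau$, and $w_\infty$ continues holomorphically to all values of $\arg\sigma$. Put
$$
W(\omega,E)=w_0w_\infty'-w_0'w_\infty .
$$
We write $f\doteq g$ if $f$ and $g$ differ by a holomorphic factor without zeros.

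**Proposition 4.1.** *For every $a\in[0,1]$ we have $D\doteq W$ on the domain of $D$.*

*Proof.* Suppose first that $\operatorname{Im}\omega>|s|+2$. By (2.4), the function $F=\chi u_H$ satisfies
$$
(\Delta F')'+2i(qx+k)F'+(\omega^2x^2+2\omega px-\mu-q^2+iq)F=0 .
$$
Both $F$ and $F'$ vanish at $x=\varepsilon$. Evaluating the Wronskian $D$ at infinity gives
$$
F=\Bigl(\frac D{2i\omega}+o(1)\Bigr)x^{-1-4i\omega}e^{-i\omega x},\qquad x\to+\infty. \tag{4.6}
$$
Hence
$$
G(X)=\int_\varepsilon^\infty e^{i\omega Xx}F(x)\,dx
$$
converges for $X>1$, and integration by parts produces no boundary terms. The transform replaces $x$ by $(i\omega)^{-1}\partial_X$ and $\partial_x$ by $-i\omega X$. This shows that $G$ solves (4.1). Define $w$ from $G$ by (4.2).

As $X\downarrow1$, formula (4.6) gives
$$
G=\Bigl(\frac{D}{2i\omega}\Gamma(-4i\omega)(-i\omega)^{4i\omega}+o(1)\Bigr)(X-1)^{4i\omega}.
$$
This identifies the coefficient of the second Frobenius solution at $X=1$. Therefore
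$$
w_0w'-w_0'w=2^{2-2s}\,\Gamma(-4i\omega)(-i\omega)^{4i\omega}D. \tag{4.7}
$$

Now let $X\to+\infty$ and put $z=-i\omega X$. For $\varepsilon>0$, Watson's lemma gives
$$
G\sim(2\varepsilon)^{\nu-iq}z^{iq+\nu-1}e^{-\varepsilon z}.
$$
For $\varepsilon=0$ we have $G=\int_0^\infty x^{-2iq}e^{-zx-2\sigma/x}f\,dx$. Rotate the contour to $x=(2\sigma/z)^{1/2}y$, $y>0$. This is allowed for large $X$: both $zx$ and $\sigma/x$ stay in the right half-plane, and $F$ has at most exponential growth. The exponent becomes $-\sqrt{2\sigma z}\,(y+1/y)$, and Laplace's method gives
$$
G\sim\sqrt\pi\,(2\sigma)^{1/4-iq}z^{iq-3/4}e^{-2\sqrt{2\sigma z}} .
$$
In both cases $w$ is recessive. Comparison with (4.5) yields $w=Cw_\infty$, where
$$
C=(-i\omega)^{iq-1/2}(2\varepsilon)^{\nu-iq}\quad(\varepsilon>0),\qquad C=\sqrt\pi\,(-i\omega)^{iq-1/2}(2\sigma)^{1/4-iq}\quad(\varepsilon=0).
$$
Thus $CW$ equals the right side of (4.7). This identity extends analytically to the whole domain of $D$, where the explicit factors are holomorphic and have no zeros. ∎

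From now on we study $W$. The next lemma is the flux argument behind mode stability on the real axis; compare [20, 22].

**Lemma 4.2.** *If $\omega>0$, $E\in\mathbb R$ and $k\ne0$, then $W(\omega,E)\ne0$.*

*Proof.* The potential is real for $\xi>0$, so $J(w)=\operatorname{Im}(w'\bar w)$ is constant for each solution. Since $w_0$ behaves like a multiple of $\xi^{1/2-4i\omega}$ at $0$, we have $J(w_0)<0$. On the real $\xi$-axis $\arg\tau=-\pi/2$. By (4.5), $J(w_\infty)>0$ if $\varepsilon>0$ or $k>0$, and $J(w_\infty)=0$ otherwise. So the two solutions are independent. ∎

Near the cuts we use the rays $\arg\tau=\pm\pi$. Let $\varepsilon>0$. Define $w_+$ by $w_+\sim\tau^{-\nu-1/2}e^{\varepsilon\tau}$ on $\arg\tau=\pi$, and put
$$
w_-(\xi)=w_+(\xi+2\pi i),\qquad W_\pm=w_0w_\pm'-w_0'w_\pm .
$$

**Lemma 4.3.** *There is a holomorphic function $S(\omega,E)$ such that*
$$
SW=W_++e^{2\pi i\nu}W_-. \tag{4.8}
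$$
*If $S=0$ and $w_+$ has no zeros on a segment $[\xi_1,\xi_1+2\pi i]$ with $\xi_1>0$, then*
$$
\frac1{2\pi i}\int_{\xi_1}^{\xi_1+2\pi i}\frac{w_+'}{w_+}\,d\xi=-\nu-\frac12-N \tag{4.9}
$$
*for some integer $N\ge0$. For fixed $m$ and $(\omega,E)$ in a compact set, $S\ne0$ whenever $\operatorname{Re}\nu$ is large enough.*

*Proof.* The asymptotics of $w_+$ holds for $0\le\arg\tau\le2\pi$. On $\arg\tau=0$ the dominant terms of $w_+$ and $e^{2\pi i\nu}w_-$ therefore cancel. Their sum is recessive and equals $Sw_\infty$ for a holomorphic $S$. This proves (4.8).

If $S=0$, then $\tau^{\nu+1/2}e^{-\varepsilon\tau}w_+$ is single valued in $|\tau|>|\omega|/2$ and tends to $1$ at infinity. The argument principle gives (4.9), where $N$ counts its zeros outside the circle $\operatorname{Re}\xi=\xi_1$.

Suppose that $S=0$ along a sequence of parameters in the compact set with $\operatorname{Re}\nu\to\infty$. Normalize the Cauchy data of $w_+$ at $\xi=1$. A subsequence converges locally uniformly in $\operatorname{Re}\xi>0$ to a nonzero solution of the limiting equation. Choose a segment on which the limit has no zeros. Then the left side of (4.9) is bounded, while the real part of the right side tends to $-\infty$. This is a contradiction. ∎

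## 5. Sectorial forms and the extremal limit

The normalizations (4.5) are not continuous at $\varepsilon=0$. We obtain a continuous one from quadratic forms on the scaled end. Let
$$
\mathcal P=\{(\varepsilon,\sigma):\varepsilon\ge0,\ \sigma\in\mathbb C\}\setminus\{(0,\sigma):\sigma\le0\}.
$$

**Lemma 5.1.** *Consider on a half-line $\tau\ge\tau_1>0$ the equation*
$$
(\tau\partial_\tau)^2w=Vw,\qquad V=\varepsilon^2\tau^2+2\sigma\tau+b(\tau).
$$
*Suppose that $(\varepsilon,\sigma)$ lies in a compact subset of $\mathcal P$, and that $b$ is continuous with $|b|\le C_0$. There is $\tau_0\ge\tau_1$, depending only on these bounds, such that the equation has exactly one solution with $w(\tau_0)=1$ that belongs to $H^1$ in the variable $\log\tau$.*

*For fixed $\varepsilon$, this solution is holomorphic in $\sigma$ and $b$. It depends continuously in $C^1_{\rm loc}$ on $(\varepsilon,\sigma,b)$, with locally uniform convergence of $b$.*

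*Proof.* Near a point $(\varepsilon_*,\sigma_*)\in\mathcal P$ take $\beta=0$ if $\varepsilon_*>0$, and $\beta=-\frac12\arg\sigma_*$ if $\varepsilon_*=0$. Then $|\beta|<\pi/2$, and for large $\tau_0\ge1$
$$
\operatorname{Re}(e^{i\beta}V)\ge c(\varepsilon^2\tau^2+\tau),\qquad\tau\ge\tau_0,
$$
with $c>0$. A finite cover gives a common $\tau_0$. The form
$$
e^{i\beta}\int_{\tau_0}^\infty\bigl(|\tau\partial_\tau y|^2+V|y|^2\bigr)\frac{d\tau}\tau
$$
is bounded and coercive on $\{y\in H_0^1:(\varepsilon\tau+\sqrt\tau)y\in L^2\}$. For fixed $\varepsilon$ it is an analytic family of closed sectorial forms. Write $w=\phi+y$, where $\phi$ is a fixed smooth cutoff equal to $1$ at $\tau_0$. The Lax–Milgram lemma gives a solution that is holomorphic in the parameters and uniformly bounded in $H^1$.

For uniqueness, let $w\in H^1$ be a solution with $w(\tau_0)=0$. The function $g=\operatorname{Re}(e^{i\beta}w'\bar w)$ of $\log\tau$ is integrable and vanishes initially. It also satisfies $g'\ge c'(|w'|^2+|w|^2)$ with $c'>0$. Hence $w=0$.

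Along a convergent sequence of parameters, the $H^1$ bound and the equation give subsequences converging in $C^1_{\rm loc}$. Uniqueness identifies their limits, which proves continuity. ∎

By uniqueness $w_\infty(\tau_0)\ne0$, and the solution in the lemma is $w_\infty/w_\infty(\tau_0)$. The lemma also applies to $w_+$, after replacing $(\tau,\sigma)$ by $(e^{-i\pi}\tau,-\sigma)$.

**Corollary 5.2.** *Fix $m$ and let $a\to1$.*

1. *On each compact subset of $(\mathbb H\setminus\mathcal L_m)\times\mathbb C$, the functions $W/w_\infty(\tau_0)$ converge uniformly to the same expression for $a=1$.*
2. *Let $m\ge1$. On each compact subset of $(\mathbb H\cap\{\operatorname{Im}\omega<0\})\times\mathbb C$, the functions $W_\pm/w_+(e^{i\pi}\tau_0)$ converge uniformly. Up to factors without zeros, the limits are the continuations of the extremal $W$ across $\mathcal L_m$, from the right for $W_+$ and from the left for $W_-$.*

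*Proof.* Convergence follows from (4.4), Lemma 5.1 and continuous dependence of $w_0$ on the parameters. For $\varepsilon=0$, the solution (4.5) continued to $|\arg\sigma\pm\pi|<\pi/2$ decays on $\arg\tau=\pm\pi$. This identifies the limits in assertion 2. ∎

## 6. Localization of the frequencies with large angular momentum

Let $\mathcal K\subset\mathbb H$ be a closed rectangle, symmetric about the real axis. We use (2.3) to pass between $\omega$ and $\nu$.

**Proposition 6.1.** *There are $\ell_0$ and $C$ such that the following holds for all $a\in[\frac12,1)$, all $m\in\mathbb Z$ and all $\ell\ge\max(\ell_0,|m|)$.*

1. *Every zero of $W(\omega,E_\ell(a\omega))$ in $\mathcal K$ satisfies $|\nu-j|\le C/\ell$ for some integer $j>\ell$.*
2. *Every disk $|\nu-j|\le\frac14$, with $j>\ell$ an integer, that lies in $\mathcal K$ contains exactly one zero, and this zero is simple.*

*Proof.* Put $L=\ell+\frac12$. By (2.2), $\mu+\frac14=L^2+O(1)$. Also $\sigma=O(L)$. Choose $m_0$ so that $|\operatorname{Im}\sigma|\ge|\operatorname{Re}\sigma|+1$ on $\mathcal K$ whenever $|m|\ge m_0$.

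*The contour.* In the variable $\eta=L\xi$, the coefficient $\eta^2V/L^2$ tends to $\eta^2-16\omega^2-\frac14$ as $\ell\to\infty$. The convergence is locally uniform in $\eta\in\mathbb C$ and uniform in the other parameters. Hence the normalized Frobenius solution $w_0$ tends to $\eta^{1/2}I_{-4i\omega}(\eta)$. The logarithmic derivative of this function tends to $1$ as $\eta\to+\infty$, uniformly on $\mathcal K$.

Let $\xi_0=T/L$ and $\alpha=\pi/2-\arg\omega$. Let $\gamma$ consist of the segments $[\xi_0,1]$ and $[1,11+i\alpha]$, followed by the horizontal half-line, on which $\tau>0$. Its direction $e^{i\vartheta}$ satisfies $0\le\vartheta\le\pi/8$. Choose first $T$ and then $\ell_0$ large. Then
$$
\Bigl|\frac{w_0'(\xi_0)}{w_0(\xi_0)}-L\Bigr|\le\frac L4,\qquad |V-L^2|\le\frac{L^2}4\quad\text{on the two segments}. \tag{6.1}
$$

*Regions without zeros.* If $W=0$, then $w_0$ decays along $\gamma$, and integration by parts gives
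$$
(w_0'\bar w_0)(\xi_0)+\int_\gamma\bigl(e^{-i\vartheta}|w_0'|^2+e^{i\vartheta}V|w_0|^2\bigr)|d\xi|=0. \tag{6.2}
$$
Multiply by $e^{i\beta}$, where $|\beta|\le\pi/4$. By (6.1), the boundary term and the contribution of the two segments have positive real parts. So (6.2) is impossible if $\operatorname{Re}(e^{i\beta}V)\ge0$ on the half-line.

If $|m|\ge m_0$, choose $\beta=\pm\pi/4$ so that $\operatorname{Re}(e^{i\beta}\sigma)\ge0$. By (4.4), $\operatorname{Re}(e^{i\beta}V)\ge L^2/2-O(L)>0$. Thus there are no zeros. No disk of assertion 2 lies in $\mathcal K$ either, so this case is finished.

From now on $|m|<m_0$, so $\sigma$ is bounded. If $\operatorname{Re}\nu\le\ell+\frac14$, take $\beta=0$. On the half-line
$$
\operatorname{Re}V\ge L^2+\varepsilon^2\tau^2-2(\ell+\tfrac14)\varepsilon\tau-O(1)\ge L^2-(\ell+\tfrac14)^2-O(1)>0 .
$$
Again there are no zeros.

*The region $\operatorname{Re}\nu\ge\ell+\frac14$.* For any solution put $y_\pm=w'\pm Lw$. In the strip $\frac12\le\operatorname{Re}\xi\le2$ we have $V=L^2+O(1)$, and so
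$$
y_\pm'=\pm Ly_\pm+O(L^{-1})(y_+-y_-). \tag{6.3}
$$
By (6.1), $\operatorname{Re}(w_0'\bar w_0)$ is positive at $\xi_0$ and increases on $[\xi_0,1]$. Hence $|y_-|\le|y_+|$ for $w_0$ at $\xi=\frac12$. Gronwall's inequality for (6.3) on $[\frac12,1]$ gives
$$
w_0(1)\neq0,\qquad w_0'(1)=Lw_0(1)\bigl(1+O(L^{-1})\bigr).
$$

On the line $\arg\tau=\pi$ we have $\operatorname{Re}(\sigma\tau)>0$, and hence $\operatorname{Re}V>0$ for $\operatorname{Re}\xi\ge1$. Thus $\operatorname{Re}(w_+'\bar w_+)$ increases to $0$, and $|y_+|\le|y_-|$ for $w_+$. Integrate (6.3) along this line from $\operatorname{Re}\xi=2$ to $\operatorname{Re}\xi=1$. Then integrate vertically, where the diagonal part of (6.3) preserves $|y_\pm|$. On $[1,1+2\pi i]$ we obtain, for some $B\ne0$,
$$
w_+=Be^{-L\xi}\bigl(1+O(L^{-1})\bigr),\qquad w_+'=-LBe^{-L\xi}\bigl(1+O(L^{-1})\bigr). \tag{6.4}
$$
It follows that $W_+\ne0$ and $W_-/W_+=-1+O(L^{-1})$.

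By the first formula in (6.4), the increment of $\log w_+$ on this segment is $-2\pi iL+O(L^{-1})$. If $S=0$, then (4.9) would give $\nu=\ell-N+O(L^{-1})$, which is outside the region. Hence $S\ne0$, and (4.8) becomes
$$
W\doteq1-e^{2\pi i\nu}\bigl(1+O(L^{-1})\bigr).
$$
This proves assertion 1. Assertion 2 follows from Rouché's theorem. ∎

## 7. Frequencies near the thresholds

In this section $m\ge1$ and $\ell$ are fixed, and $\lambda=\lambda_{\ell m}$. We put $E=E_\ell(a\omega)$ and regard $W$ as a function of $\nu$.

**Lemma 7.1.** *Let $\lambda=-i\delta$ with $\delta>0$. Then $|Z|$ does not depend on $\varepsilon$, and*
$$
0<|Z|<e^{-2\pi\delta}. \tag{7.1}
$$
*For any complex $Z$ with $|Z|<e^{-2\pi\delta}$, equation (3.2) has one simple root in each strip $n<\operatorname{Re}\nu<n+1$, $n=0,1,\dots$, and no other roots.*

*Proof.* For integer $s$ and real $y$, the reflection formula gives $\prod_\pm|\Gamma(\frac12+iy\pm s)|=\pi/\cosh\pi y$. Hence
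$$
|Z|=e^{-\pi\delta}\,\frac{\cosh\pi(m-\delta)}{\cosh\pi(m+\delta)} .
$$
The upper bound in (7.1) is thus equivalent to $1+2\cosh\pi\delta<e^{2\pi m}$. From (2.1),
$$
E_\ell(m/2)\ge\ell(\ell+1)-\tfrac14m^2-m|s|\ge-\tfrac14m^2 ,
$$
so $\delta<\sqrt2\,m$. Since $3e^{\sqrt2\pi m}<e^{2\pi m}$ for $m\ge1$, this proves (7.1).

Write $\nu=x+iy$ and $g(y)=-\log|\Gamma(\frac12-x-iy)|$. The two terms in (3.2) have moduli $e^{g(y+\delta)}$ and $|Z|e^{g(y-\delta)}$. We have
$$
g'(y)=\sum_{j\ge0}\frac{y}{(j+\frac12-x)^2+y^2}.
$$
If $x\le0$ or $x\in\mathbb Z$, then $|g'|\le\pi\tanh\pi|y|<\pi$. If $x$ is bounded and $|y|\to\infty$, then $|g'|\to\pi/2$. In all these cases the first term of (3.2) is strictly larger in modulus than the second. The first term has one simple zero in each strip, so Rouché's theorem applies. ∎

**Lemma 7.2.** *Let $\varepsilon_j\downarrow0$ and $\varepsilon_j\nu_j\to0$. For $\varepsilon=\varepsilon_j$ the following formulas hold uniformly in the disks $|\nu-\nu_j|\le1$.*

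(a) *If $\nu_j$ converges, then $W\doteq M(\nu)+o(1)$.*

(b) *If $|\nu_j|\to\infty$ and $\nu_j/|\nu_j|$ has a limit different from $1$, then*
$$
W\doteq1-Z(-\nu)^{2\lambda}+o(1),\qquad|\arg(-\nu)|<\pi .
$$

(c) *If $|\nu_j|\to\infty$ and $\arg\nu_j\to0$, then*
$$
W\doteq\bigl[1-Z(e^{-i\pi}\nu)^{2\lambda}+o(1)\bigr]+e^{2\pi i(\nu-\lambda)}\bigl[1-Z(e^{i\pi}\nu)^{2\lambda}+o(1)\bigr].
$$

*The formulas in* (b) *and* (c) *also hold with $M$ in place of $W$.*

*Proof.* The statement about $M$ follows from Stirling's formula and the identity
$$
\frac{\pi}{\Gamma(\frac12\pm\lambda-\nu)}=\Gamma(\tfrac12\mp\lambda+\nu)\cos\pi(\nu\mp\lambda).
$$
To treat $W$, put $h=\varepsilon_j$ in case (a), and $h=\varepsilon_j|\nu_j|$ otherwise. Then $h\to0$, and $\varepsilon$, $\sigma$, $\omega-m/2$ and $\mu+\frac14-\lambda^2$ are all $O(h)$. We first consider (a) and (b).

*The solution $w_0$.* It converges locally uniformly to the solution given by (4.2) with $\omega=m/2$ and
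$$
G={}_2F_1\bigl(\tfrac12+\lambda-iq,\ \tfrac12-\lambda-iq;\ 1-2im;\ \tfrac{1-X}2\bigr).
$$
By the hypergeometric connection formula [16, §15.8], a constant multiple of this limit behaves, as $|\tau|\to\infty$, like
$$
P(\lambda)\tau^\lambda+P(-\lambda)\tau^{-\lambda},\qquad P(\lambda)=\frac{\Gamma(2\lambda)(-im)^{-\lambda}}{\prod_\pm\Gamma(\frac12+\lambda-im\pm s)}. \tag{7.2}
$$
The Gamma functions in the denominator are finite, because $m\ge1$ and $s\in\mathbb Z$.

*The solution $w_\infty$.* In the variable $\hat\tau=h\tau$, equation (4.3) has the form considered in Lemma 5.1. Its parameters $(\varepsilon/h,\sigma/h)$ stay in a compact subset of $\mathcal P$, and $b\to\lambda^2$ by (4.4). Hence the normalized $w_\infty$ converges to a nonzero multiple of the decaying solution of the limiting equation. This solution is
$$
(2\hat\tau)^{-1/2}\mathrm W_{\nu,\lambda}(2\hat\tau)\ \text{ in case (a)},\qquad 2K_{2\lambda}\bigl(2\sqrt{2\hat\sigma\hat\tau}\bigr)\ \text{ in case (b)}.
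$$
Here $\mathrm W_{\nu,\lambda}$ is the Whittaker function and $\hat\sigma=\lim\sigma/h$. By [16, §§10.27, 13.14], as $\hat\tau\to0$ these functions behave like
$$
A(\lambda)\hat\tau^{-\lambda}+A(-\lambda)\hat\tau^{\lambda}, \tag{7.3}
$$
where
$$
A(\lambda)=\frac{2^{-\lambda}\Gamma(2\lambda)}{\Gamma(\frac12+\lambda-\nu)}\ \text{ in case (a)},\qquad A(\lambda)=(2\hat\sigma)^{-\lambda}\Gamma(2\lambda)\ \text{ in case (b)}.
$$

For $\lambda>0$ only the first terms of (7.2) and (7.3) are retained. They give the leading behaviour also when $2\lambda$ is an integer. For $\lambda=0$ the two expressions are replaced by $P_0\log\tau$ and $-A_0\log\hat\tau$, where $P_0$ and $A_0$ are obtained by omitting the factor $\Gamma(2\lambda)$.

*Matching.* Let $\tau_1$ be a large constant. By (4.4),
$$
V-\lambda^2=O(|\tau|^{-1})\ \text{ for }\tau_1\le|\tau|\le h^{-1/2},\qquad V-\lambda^2=O(|\hat\tau|)\ \text{ for }h^{1/2}\le|\hat\tau|\le1 .
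$$
Write (4.3) as a Volterra equation relative to $w''=\lambda^2w$. Start at $|\tau|=\tau_1$ for $w_0$, and at $|\hat\tau|=1$ for $w_\infty$. On the way to the midpoint $|\tau|=h^{-1/2}$, the perturbation decays exponentially in the $\xi$-distance from the starting point, uniformly in $j$.

Gronwall's inequality and dominated convergence now show that, at the midpoint, the normalized solutions and their derivatives are given by (7.2), (7.3) and their derivatives. If $\lambda\ne0$, the errors are $o(h^{-\operatorname{Re}\lambda/2})$. If $\lambda=0$, they are $o(|\log h|)$ for the functions and $o(1)$ for the derivatives. The Wronskian of the normalized solutions is therefore
$$
\begin{cases}
-2\lambda\bigl(P(\lambda)A(\lambda)h^{-\lambda}-P(-\lambda)A(-\lambda)h^{\lambda}\bigr)+o(1),&\lambda=-i\delta,\\[2pt]
-2\lambda h^{-\lambda}\bigl(P(\lambda)A(\lambda)+o(1)\bigr),&\lambda>0,\\[2pt]
(\log h)\bigl(P_0A_0+o(1)\bigr),&\lambda=0.
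\end{cases} \tag{7.4}
$$
Inserting $P$ and $A$, and using (3.1), proves (a) and (b).

*Case* (c). Apply the argument of case (b) to $w_+$ on the ray $\arg\tau=\pi$. The variable is now $e^{-i\pi}\hat\tau$, and $-\sigma/h\to1$. By periodicity, the same limit describes $w_-$ on the ray $\arg\tau=-\pi$, in the variable $e^{i\pi}\hat\tau$. With a common normalization, $W_\pm$ is thus given by (7.4) with $\hat\sigma=1$ and with $h$ replaced by $e^{\mp i\pi}h$. Up to a common factor without zeros,
$$
W_\pm=e^{\pm i\pi\lambda}\bigl[1-Z(e^{\mp i\pi}\nu)^{2\lambda}+o(1)\bigr].
$$
Since $\operatorname{Re}\nu\to\infty$, Lemma 4.3 gives $S\ne0$. Formula (4.8) completes the proof. ∎

**Proposition 7.3.** *There is $\rho_1>0$ such that in the region $\varepsilon(1+|\nu|)\le\rho_1$ the zeros of $W$ are simple and have uniformly bounded imaginary parts. They correspond one-to-one to the roots $\nu_{\ell n}$, except possibly within distance $1$ of the boundary of the region. The distance between corresponding points tends to zero as $\varepsilon(1+|\nu|)\to0$.*

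*Proof.* Take any sequence with $\varepsilon_j(1+|\nu_j|)\to0$, and pass to a subsequence of one of the types in Lemma 7.2. By (7.1), the expression in (b) and the brackets in (c) are bounded and bounded away from zero.

Put $\zeta=\nu-\nu_j$. After passing to a further subsequence and multiplying by functions without zeros, $W$ and $M$ converge uniformly on $|\zeta|\le1$ to the same function $\Phi(\zeta)$:

- in case (a), $\Phi$ is a translate of (3.2), with a limiting value of $Z$;
- in case (c) with $\operatorname{Im}\nu_j$ bounded, $\Phi=c_++c_-e^{2\pi i\zeta}$ with $c_\pm\ne0$;
- in case (b), and in case (c) with $|\operatorname{Im}\nu_j|\to\infty$, $\Phi$ is a nonzero constant.

In every case $\Phi$ is not identically zero and has only simple zeros. Apply Hurwitz's theorem, choosing $\nu_j$ to be zeros of $W$ or of $M$. As $\varepsilon(1+|\nu|)\to0$, each zero of either function approaches a zero of the other. The zeros of each function stay simple and uniformly separated, and their imaginary parts stay bounded. These properties give the proposition. ∎

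## 8. The limit of the spectrum

*Proof of Theorem 3.1.* By Proposition 4.1 we may work with $W$. Choose a rectangle $\mathcal K$ as in Section 6 whose interior contains the compact set under consideration. Take $\ell_0$ from Proposition 6.1. Only finitely many pairs $(\ell,m)$ have $\ell<\ell_0$. For each $m$ put
$$
\Pi_m(\omega)=\prod_{\ell<\ell_0}W(\omega,E_\ell(a\omega)).
$$
This function is holomorphic in the interior of $\mathcal K$, with $\mathcal L_m$ removed if $a=1$. That domain is connected. By Lemma 4.2, neither $\Pi_m$ nor any function $W(\omega,E_\ell(a\omega))$ with $\ell\ge\ell_0$ vanishes identically.

**1.** For $\ell\ge\ell_0$ and $a<1$, Proposition 6.1 places all zeros within $O(\varepsilon)$ of $\mathcal L_m$, uniformly in $\ell$ and $m$. By Corollary 5.2 and Hurwitz's theorem, these $\ell$ produce no extremal frequencies inside $\mathcal K$.

For $\ell<\ell_0$, the same argument with Proposition 7.3 shows that there are no extremal zeros in a slit disk about $m/2$. Near any other point of $\mathcal L_m$, the extremal $\Pi_m$ continues holomorphically from either side. Hence its zeros have no accumulation point inside $\mathcal K$.

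**2.** For small $\varepsilon$, the numbers $\ell\ge\ell_0$ produce no frequencies in $\overline U$. By Corollary 5.2, each of the finitely many nontrivial products $\Pi_m$ converges near $\overline U$ after normalization. Hurwitz's theorem gives the assertion.

**3.** For $\ell<\ell_0$, let $\omega_{\ell n}$ be the zero that corresponds to $\nu_{\ell n}$ in Proposition 7.3. Choose $\rho$ small enough for these finitely many $\ell$. For $\ell\ge\ell_0$, let $\omega_{\ell n}$ be the zero with $j=\ell+n+1$ in Proposition 6.1. The two propositions show that these are all the zeros in the disk.

By (2.2), $\lambda_{\ell m}=\ell+\frac12+O(1/\ell)$. For $\ell\ge\ell_0$, the value of $\nu$ at $\omega_{\ell n}$ therefore differs from $\nu_{\ell n}$ by $O(1/\ell)$, uniformly in $n$ and $\varepsilon$. In particular, if $\ell_0$ is large, the labels in the two propositions agree whenever both apply. For each fixed $\ell$ the difference tends to zero as $\kappa(n+1)\to0$, by Proposition 7.3. Hence it tends to zero uniformly in $\ell$. Formula (3.3) now follows from (2.3), since $a=1+O(\kappa^2)$ and $\varepsilon/2=\kappa+O(\kappa^2)$.

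**4.** Azimuthal numbers other than $m$ contribute $O(1)$ frequencies, by the argument of assertion 2. For the azimuthal number $m$, Proposition 6.1 identifies the frequencies with $\ell\ge\ell_0$ with the pairs of integers
$$
\max(\ell_0,m)\le\ell<j\le2Y/\varepsilon+O(1).
$$
Their number is $2Y^2/\varepsilon^2+O(1/\varepsilon)=Y^2/(2\kappa^2)+O(1/\kappa)$.

It remains to show that $\Pi_m$ has $O(1/\varepsilon)$ zeros in the rectangle. Near $m/2$ this follows from Proposition 7.3. Away from $\mathcal L_m$ the number of zeros is bounded. Consider a small disk centred at a point of $\mathcal L_m\setminus\{m/2\}$. By (4.8), $\Pi_m$ divides the holomorphic function
$$
H=\prod_{\ell<\ell_0}\bigl(W_++e^{2\pi i\nu}W_-\bigr)(\omega,E_\ell(a\omega)),
$$
where $W_\pm$ are normalized as in Corollary 5.2. On the disk $|H|\le e^{C/\varepsilon}$. In its right half $e^{2\pi i\nu}\to0$, so $H$ converges there to the extremal $\Pi_m$ times a function without zeros. Thus $H$ has a nonzero limit at some point close to the centre. Jensen's formula bounds the number of zeros in a smaller concentric disk by $O(1/\varepsilon)$. Finitely many such disks cover the relevant part of the ray.

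**5.** Off the rays the statement follows from assertions 1 and 2. By assertion 4, for $0<Y_1<Y_2$ the number of frequencies with $|\operatorname{Re}\omega-m/2|\le\frac14$ and $Y_1<|\operatorname{Im}\omega|\le Y_2$ tends to infinity. Only boundedly many of them lie outside any fixed neighbourhood of $\mathcal L_m$. Hence every point of $\mathcal L_m$ is a limit of frequencies as $a\uparrow1$. ∎

**Remark 8.1.** A single angular branch also fills the cut. Let $\omega_*\in\mathcal L_m\setminus\{m/2\}$, and let $E(c)$ be a branch of angular eigenvalues holomorphic near $\omega_*$. Suppose that neither continuation of the extremal function $D(\omega,E(\omega))$ vanishes at $\omega_*$. By Lemma 4.3 and Corollary 5.2, the nearby zeros for $a$ close to $1$ are given by
$$
\nu-\frac1{2\pi i}\log\Bigl(-\frac{W_+}{W_-}\Bigr)\in\mathbb Z .
$$
The logarithm is bounded, and the $\omega$-derivative of the left side is $2i/\varepsilon+O(1)$. So these zeros are simple, lie within $O(\kappa)$ of the ray, and have spacing $\kappa+O(\kappa^2)$.
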